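# The Goldman Lie algebra determines the surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Goldman Lie algebra, as an abstract Lie algebra with no distinguished basis, determines an oriented surface up to homeomorphism. The only exception is the pair formed by the sphere and the plane. The surfaces may be closed, punctured or of infinite type. More precisely, for hyperbolic surfaces every isomorphism of Goldman Lie algebras agrees with a homeomorphism on simple closed curves, up to scalars, reversal of curves and central terms. The corresponding statement for all closed curves is false: we construct non-geometric automorphisms, which even preserve the Turaev cobracket.

## 1. Introduction

Throughout, $K$ is a field of characteristic zero. Surfaces are connected, oriented, second countable and without boundary. (A compact surface with boundary may be replaced by its interior.) A *class* on a surface $\Sigma$ is a free homotopy class of oriented loops, that is, a conjugacy class in $\Gamma=\pi_1\Sigma$. The set of classes is $\hat\Gamma$. The Goldman Lie algebra [Go2] is $\mathfrak g(\Sigma)=K\hat\Gamma$ with the bracket
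$$[x,y]=\sum_{p\in x\cap y}\varepsilon_p\; x*_py .$$

A basic question is how much of the topology of $\Sigma$ can be recovered from this algebra; see [CK] for a recent account.

### Previous results

Goldman [Go2] showed that the bracket detects disjointness from a simple curve. Chas [Ch] and Chas–Gadgil [CG] recovered intersection numbers by counting terms in brackets. Gadgil [Ga] proved that a homotopy equivalence of compact surfaces with boundary is homotopic to an orientation-preserving homeomorphism exactly when it preserves the bracket. Das, Gadgil and Nair [DGN] proved the same for non-compact surfaces other than the plane and the annulus.

All these results take the basis $\hat\Gamma$ as given. The last two also assume that the isomorphism of Lie algebras is induced by a map of surfaces. Among invariants that do not refer to the basis, the center was computed by Etingof [Et] and Kabiraj [Ka]. For a related commutative object, the coordinate ring of the $\mathrm{SL}_2$-character variety, rigidity theorems were proved by Marché–Simon [MS] and Kim [Ki]. To our knowledge, it was not known whether the Lie algebra itself determines the surface, even in finite type.

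### New results

Call $\Sigma$ *hyperbolic* if $\Gamma$ is non-abelian. An *essential curve* is a simple closed curve, up to isotopy, that bounds neither a disc nor a once-punctured disc. For an essential curve $\alpha$ and $0\ne u\in\mathfrak g(\Sigma)$, let $i(\alpha,u)$ be the largest geometric intersection number of $\alpha$ with a class in the support of $u$. The symbol $\equiv$ between elements of $\mathfrak g(\Sigma)$ means equality modulo the center.

**Theorem A.** *Let $\Sigma,\Sigma'$ be hyperbolic surfaces, of finite or infinite type, and let $\Phi:\mathfrak g(\Sigma)\to\mathfrak g(\Sigma')$ be any isomorphism of Lie algebras over $K$. There is a homeomorphism $h:\Sigma\to\Sigma'$ such that the following hold for every oriented essential curve $\alpha$.*

1. *There are $c\in K^\times$ and $e\in\{\pm1\}$, depending on $\alpha$, such that*
$$\Phi(\alpha^k)\equiv \deg(h)\,c^k\,h(\alpha)^{ek}\qquad\text{for all }k\in\mathbb Z .$$
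2. *$i(h(\alpha),\Phi(u))=i(\alpha,u)$ for all $u\neq0$.*

The constants are unavoidable. The map $\deg(h)h_*$, the reversal $x\mapsto x^{-1}$, and the map $x\mapsto\eta(x)x$ for a homomorphism $\eta:\Gamma\to K^\times$ are all Lie algebra isomorphisms.

**Corollary B.**

1. *Two surfaces have isomorphic Goldman Lie algebras, over $K$ or over $\mathbb Z$, if and only if they are homeomorphic or they are the sphere and the plane.*
2. *Let $\Sigma$ be hyperbolic, and not of finite type $(g,n)=(0,3),(0,4),(1,1),(1,2)$ or $(2,0)$. Then $\Phi\mapsto h$ is a split surjection from $\operatorname{Aut}\mathfrak g(\Sigma)$ onto the extended mapping class group.*

One might expect Theorem A(1) to hold for all classes, as it does for the induced maps considered in [Ga, DGN]. It does not.

**Theorem C.** *Let $\Sigma$ be a hyperbolic surface containing an essential curve. There is a one-parameter group $(\Phi_s)_{s\in K}$ of automorphisms of $\mathfrak g(\Sigma)$ that preserve the Turaev cobracket and fix every power of every simple closed curve, such that*
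$$\Phi_s(x)=x+sv$$
*for some figure-eight class $x$ and some non-central combination $v$ of simple curves.*

Thus the Lie algebra determines the surface and its simple curves, but not its basis. We do not determine the whole kernel of the map in Corollary B(2).

The main tool is a statement about characters. For a field $L\supset K$, an *$L$-character of degree $N$* is a function $\Gamma\to L$ that is the trace of a representation $\Gamma\to\mathrm{GL}_N(\bar L)$. We regard it as a $K$-linear map $K\hat\Gamma\to L$. A linear automorphism $\Psi$ of $K\hat\Gamma$ *preserves characters* if, for all $L$ and $N$, both $\chi\circ\Psi$ and $\chi\circ\Psi^{-1}$ are $L$-characters of degree $N$ whenever $\chi$ is.

**Theorem D.** *Let $\Gamma$ be the fundamental group of a hyperbolic surface, and let $\Psi$ be a linear automorphism of $K\hat\Gamma$ that preserves characters. Then there are a homomorphism $\eta:\Gamma\to K^\times$ and a permutation $\tau$ of $\hat\Gamma$ such that*
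$$\Psi(x)=\eta(x)\tau(x),\qquad \tau(x^k)=\tau(x)^k\qquad(x\in\hat\Gamma,\ k\in\mathbb Z).$$

### Method

As in Ivanov's work [Iv], we reduce to the rigidity of the curve complex. The difficulty is to recognize simple curves among arbitrary linear combinations of classes.

For this we transport the Dehn twist $T_\alpha$ to the automorphism $\Psi=\Phi T_\alpha\Phi^{-1}$. Goldman's twist flows [Go2] and the logarithms of Kawazumi–Kuno [KK] suggest viewing $T_\alpha$ as the exponential of an inner derivation. Section 3 proves a version of this that survives transport by $\Phi$, and deduces that $\Psi$ preserves characters.

Section 4 proves Theorem D using division algebras attached to solvable covers. It follows that $\Phi$ carries the centralizer of $\alpha$ to a subspace spanned by classes. Section 5 deduces Theorem A from this, and Section 6 proves Theorem C.

## 2. Centralizers and the action of a simple curve

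Let $\Sigma$ be hyperbolic and write $\mathfrak g=\mathfrak g(\Sigma)$. Give $\Sigma$ a complete hyperbolic metric by gluing pairs of pants with boundary lengths $1$, with a funnel at each puncture. Every non-trivial element of $\Gamma$ then has an axis in $\mathbb H^2$.

Two classes *cross* if they have representatives in $\Gamma$ whose axes meet transversally. A non-trivial class that does not cross itself is a power of a simple closed geodesic. That geodesic is either essential or *peripheral*, meaning that it bounds a funnel. Peripheral classes cross nothing.

Write $|w|$ for the class of $w\in\Gamma$, and $\varepsilon(x,w)\in\{0,\pm1\}$ for the sign of the crossing of the axes. Computing the bracket with geodesics gives (see [CG, §3])
$$[\,|x|,|y|\,]=\sum_{g\in\langle x\rangle\backslash\Gamma/\langle y\rangle}\varepsilon(x,gyg^{-1})\,|xgyg^{-1}| .\tag{1}$$
In particular, classes that do not cross commute. The next lemma is a variant of the non-cancellation argument of [CG].

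**Lemma 2.1.** *If $x$ is a class and $[x^k,u]=0$ for all $k\geq1$, then no class in the support of $u$ crosses $x$.*

*Proof.* We may assume that $x$ is non-trivial. Represent it by an element $x\in\Gamma$ with axis $\ell$, and let $\langle x_0\rangle$ be the stabilizer of $\ell$. Consider the elements of $\Gamma$ that represent a class in the support of $u$ and whose axes cross $\ell$. Let $W$ be a set of representatives for them modulo conjugation by $\langle x_0\rangle$. The set $W$ is finite, and (1) gives
$$[x^k,u]=k\sum_{w\in W}c_w|x^kw|,\qquad c_w\ne0 .$$
It suffices to show that the classes $|x^kw|$ are distinct for large $k$.

Let $o$ be the point where the axis of $w$ meets $\ell$. The $\langle x^kw\rangle$-translates of $[w^{-1}o,o]\cup[o,x^ko]$ form a broken geodesic. The axis of $x^kw$ passes through the midpoints of its segments (write $x^k$ and $w$ as products of half-turns). So the broken geodesic and the axis stay within a distance of each other that is bounded independently of $k$.

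Suppose $gx^kwg^{-1}=x^kw'$ with $w,w'\in W$. Then $g[o,x^ko]$ lies at bounded distance from the broken geodesic for $x^kw'$. Hence $g\ell$ stays at bounded distance from some line $(x^kw')^j\ell$ along a length that tends to infinity with $k$. By discreteness, distinct translates of $\ell$ cannot do this. So for large $k$ the element $g_1=(x^kw')^{-j}g$ lies in $\langle x_0\rangle$. It also conjugates $x^kw$ to $x^kw'$, so $g_1wg_1^{-1}=w'$ and $w=w'$. ∎

For an oriented essential curve $\alpha$, let $A_\alpha$ be the span of the $\alpha^k$ with $k\ne0$. Let $Z_\alpha$ be the span of the classes that do not cross $\alpha$. Part (a) below is known in finite type [Et, Ka].

**Lemma 2.2.**

(a) *The center $C$ of $\mathfrak g$ is spanned by the trivial class and the powers of peripheral curves.*

(b) *The centralizer of $Z_\alpha$ is $A_\alpha\oplus C$. In particular, $Z_\alpha\subset Z_\beta$ implies $\beta=\alpha^{\pm1}$.*

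(c) *For every $u\in\mathfrak g$ there is a compact subsurface $S$ such that the double centralizer of $u$ lies in the span of $C$ and the classes of loops in $S$.*

*Proof.* (a) By Lemma 2.1, a class in the support of a central element crosses nothing. Every essential curve crosses some class.

(b) By Lemma 2.1, a class $y$ in the support of an element centralizing $Z_\alpha$ crosses no class in $Z_\alpha$. So it does not cross $\alpha$, hence lies in $Z_\alpha$, hence does not cross itself. An essential curve that is disjoint from $\alpha$ and different from it is crossed by some curve disjoint from $\alpha$. Therefore $y\in A_\alpha\oplus C$. The other inclusion follows from (1).

(c) Let $S$ be a compact subsurface with geodesic boundary containing the geodesics in the support of $u$. Let $y$ be in the support of an element of the double centralizer. A class that crosses nothing in the support of $u$ commutes with $u$, as do its powers. By Lemma 2.1, $y$ crosses no such class.

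In particular $y$ does not cross $\partial S$. If $y$ is non-trivial and does not lie in $S$, then it lies outside $S$ and crosses no closed geodesic outside $S$. It is then a power of a peripheral curve. ∎

Now fix $\alpha$. Let the polynomial ring $R=K[p_k:k\in\mathbb Z\smallsetminus0]$ act on $\mathfrak g$ by
$$p_k=\tfrac1k\operatorname{ad}(\alpha^k).$$
Let $T=T_\alpha$ be the Dehn twist that inserts $\alpha^\varepsilon$ at each crossing of sign $\varepsilon$. Let $\mathfrak g_{a,b}$ be the span of the classes whose geodesics have $a$ positive and $b$ negative crossings with $\alpha$. Thus $\mathfrak g=\bigoplus\mathfrak g_{a,b}$ and $\mathfrak g_{0,0}=Z_\alpha$.

Put $n=a+b$, and fix signs $\varepsilon_1,\dots,\varepsilon_n$ of which $a$ are positive. Make $M_{a,b}=K[t_1^{\pm1},\dots,t_n^{\pm1}]$ an $R[T^{\pm1}]$-module by
$$p_k\mapsto\sum_i\varepsilon_it_i^k,\qquad T\mapsto\prod_it_i^{\varepsilon_i}.$$
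The following lemma repackages the normal forms used in [Ch].

**Lemma 2.3.** *The space $\mathfrak g_{a,b}$ is an $R[T^{\pm1}]$-module, and it embeds in a direct sum of copies of $M_{a,b}$. Each class in it is the image of $1$ under a module map $M_{a,b}\to\mathfrak g_{a,b}$.*

*Proof.* The case $n=0$ is clear. Represent $\alpha$ by an element of $\Gamma$ with axis $\ell$. A *marked class* is an element $w\in\Gamma$ whose axis crosses $\ell$, taken up to conjugation by $\langle\alpha\rangle$.

Suppose $|w|\in\mathfrak g_{a,b}$. Write $w=y_1\cdots y_n$, where $\ell,\ y_1\ell,\ y_1y_2\ell,\dots,w\ell$ are the consecutive lifts of $\alpha$ crossed by the axis of $w$. The $y_i$ are unique up to moving powers of $\alpha$ between neighbours. For $\mathbf k\in\mathbb Z^n$ put
$$t^{\mathbf k}w=\alpha^{k_1}y_1\cdots\alpha^{k_n}y_n .$$
Since $\alpha$ preserves each side of $\ell$, the new sequence of lifts does not backtrack in the tree dual to the lifts of $\alpha$. So $t^{\mathbf k}w$ has $n$ crossings, with the same signs as $w$. This defines an action of $\mathbb Z^n$ on these marked classes.

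The action is free. Suppose $t^{\mathbf k}w=\alpha^jw\alpha^{-j}$, and compare the successive lifts crossed. Distinct lifts have stabilizers with trivial intersection. So we get $k_1=j$, then $k_2=\dots=k_n=0$, and finally $j=0$.

The span of these marked classes is therefore a direct sum of copies of $M_{a,b}$, after reordering variables. By (1) and the definition of $T$, the map $w\mapsto|w|$ is a module map onto $\mathfrak g_{a,b}$. On marked classes, its fibres are the orbits of the rotation $y_1\cdots y_n\mapsto y_2\cdots y_ny_1$. This rotation has finite order and commutes with $R$ and $T$, so averaging over it gives a section. ∎

Let $\mathfrak p_{a,b}$ be the prime ideal $\ker(R\to M_{a,b})$. The Jacobian of $p_1,\dots,p_n$ is a non-zero multiple of a Vandermonde determinant. So $R/\mathfrak p_{a,b}$ has transcendence degree $a+b$.

**Corollary 2.4.**

(a) *$Z_\alpha$ is the centralizer of $\alpha$. It is also the set of $u$ whose $T$-orbit spans a finite-dimensional space.*

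(b) *For $u\ne0$, the annihilator $\operatorname{Ann}_R(u)$ is the intersection of the $\mathfrak p_{a,b}$ for which $u$ has a non-zero component in $\mathfrak g_{a,b}$. Hence $i(\alpha,u)$ is the largest transcendence degree of $R/\mathfrak p$ over the primes $\mathfrak p\supset\operatorname{Ann}_R(u)$.*

*Proof.* Each $M_{a,b}$ is a domain. If $a+b>0$, then $p_1$ and all non-zero polynomials in $T$ have non-zero image in it. Now apply Lemma 2.3. ∎

## 3. Conjugates of Dehn twists preserve characters

We use the following theorem of Taylor [Ta, Theorem 1], based on work of Procesi. A class function $\chi:\Gamma\to L$ is an $L$-character of degree $N$ if and only if $\chi(1)=N$ and, for all $\gamma_0,\dots,\gamma_N\in\Gamma$,
$$\sum_{\pi\in S_{N+1}}\operatorname{sgn}(\pi)\prod_{\text{cycles }(i_1\dots i_r)\text{ of }\pi}\chi(\gamma_{i_1}\cdots\gamma_{i_r})=0.\tag{2}$$

**Proposition 3.1.** *Let $\Phi$ be as in Theorem A, and let $\alpha$ be an essential curve on $\Sigma$. Then $\Psi=\Phi T_\alpha\Phi^{-1}$ preserves characters of $\Gamma'=\pi_1\Sigma'$.*

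*Proof.* Let $\chi=\operatorname{tr}\rho$ have degree $N$. We verify Taylor's criterion for $\chi\circ\Psi^{\pm1}$. The matrix entries of $\Phi^{\pm1}$ and of $\rho$ generate a countable field, which embeds in $\mathbb C$. So we may assume $K=L=\mathbb C$. Put $\varphi=\chi\circ\Phi$.

*Step 1. The functionals $\varphi\circ\operatorname{ad}(\alpha^k)$, $k\in\mathbb Z$, span a finite-dimensional space.*

A loop $x$ on $\Sigma'$, together with its monodromy, is a $1$-cycle with coefficients in the local system $\operatorname{End}(\mathbb C^N)$. As in [Go2],
$$\chi([x,y])=\sum_p\varepsilon_p\operatorname{tr}\big(\rho(x_p)\rho(y_p)\big)$$
is the intersection pairing of two such cycles. So for $v\in\mathfrak g(\Sigma')$, the functional $\chi\circ\operatorname{ad}v$ depends only, and linearly, on the image of $v$ in $H_1(\Sigma';\operatorname{End}\mathbb C^N)$.

By Corollary 2.4(a), every $\Phi(\alpha^k)$ lies in the double centralizer of $\Phi(\alpha)$. By Lemma 2.2(c), these elements are supported, modulo the center, in one compact subsurface. The twisted homology of that subsurface is finite-dimensional, which proves the claim.

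*Step 2. For every finite set $X$ of classes on $\Sigma$ there is $v\in A_\alpha$ such that, for each $x\in X$, the series*
$$F_x(s)=\sum_{m\ge0}\frac{s^m}{m!}\,\varphi\big((\operatorname{ad}v)^mx\big)$$
*is entire and satisfies $F_x(\pm1)=\varphi(T_\alpha^{\pm1}x)$.*

Fix $x\in X$ and a module map $M=M_{a,b}\to\mathfrak g(\Sigma)$ sending $1$ to $x$. Let $\varphi_x$ be the pull-back of $\varphi$ to $M$. Let $B$ be the quotient of $M$ by the largest ideal contained in $\ker\varphi_x$. For $f=\sum f_kt^k\in\mathbb C[t^{\pm1}]$ put
$$\langle f\rangle=\sum_i\varepsilon_if(t_i)\in B.$$
If $f_0=0$, multiplication by $\langle f\rangle$ corresponds to $\operatorname{ad}v_f$, where $v_f=\sum f_k\alpha^k/k$. If moreover $\varphi\circ\operatorname{ad}v_f=0$, then $\langle f\rangle=0$. So by Step 1, the elements $\langle f\rangle$ form a finite-dimensional subspace $W\subset B$.

In a finitely generated commutative $\mathbb C$-algebra, the ideals of finite codimension have zero intersection. Choose such an ideal $J\subset B$ with $J\cap W=0$. Choose a polynomial $q$ with $q(0)\ne0$ and $q(t_i)\in J$ for all $i$. Then
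$$\langle f\rangle=0\quad\text{whenever }q\mid f.\tag{3}$$
Taking a product, we may use the same $q$ for all $x\in X$.

Choose a branch of the logarithm near each root of $q$. Choose a polynomial $f$ with $f(0)=0$ that agrees with these branches to the order of vanishing of $q$. Put $v=v_f$.

At a complex point $(z_1,\dots,z_n)$ of $\operatorname{Spec}B$, the measure $\sum\varepsilon_i\delta_{z_i}$ annihilates all multiples of $q$, by (3). So it is supported on the roots of $q$, with integer weights of absolute value at most $n$. Hence $\langle f\rangle$ takes finitely many values on $\operatorname{Spec}B$, and it is algebraic over $\mathbb C$ by the Nullstellensatz. Therefore $\exp(s\langle f\rangle)\in B$ is defined, and $F_x(s)=\varphi_x(\exp(s\langle f\rangle))$ is entire.

It remains to show that $\exp\langle f\rangle=\prod t_i^{\varepsilon_i}$. It suffices to check this in each finite-dimensional quotient $B_1$ of $B$. Choose a multiple $q_1$ of $q$ with $q_1(0)\ne0$ and $q_1(t_i)=0$ in $B_1$. Choose a polynomial $\tilde f$ that agrees with branches of the logarithm to the order of vanishing of $q_1$, using the earlier branches at the roots of $q$. Then $\langle f\rangle=\langle\tilde f\rangle$ by (3), and $\exp\tilde f(t_i)=t_i$ in $B_1$. This gives the required identity.

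*Step 3. Conclusion.*

Fix an instance of (2). Let $X$ contain the support of $\Phi^{-1}|\gamma|$ for $\gamma=1$ and for each of the finitely many products $\gamma$ occurring in that instance. Take $v$ from Step 2.

Represent the classes in $\Phi(v)$ by loops missing the base point of $\Sigma'$. Inserting these loops, with signs, at their intersections with based loops defines a derivation $\sigma$ of the group algebra $\mathbb C\Gamma'$ [KK, §3.2]. On classes it induces $\operatorname{ad}\Phi(v)$. So $\rho\circ\exp(s\sigma)$ is a representation $\Gamma'\to\mathrm{GL}_N(\mathbb C[[s]])$, and its trace is
$$\varphi\circ\exp(s\operatorname{ad}v)\circ\Phi^{-1}.$$
This trace takes the value $N$ at $1$ and satisfies our instance of (2). By Step 2, these are identities between entire functions of $s$. Setting $s=\pm1$ gives the same identities for $\chi\circ\Psi^{\pm1}$. ∎

## 4. Proof of Theorem D

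We may assume that $K$ is algebraically closed. The group $\Gamma$ is either non-abelian free or the fundamental group of a closed surface of genus at least $2$. "Irreducible" always means irreducible over an algebraic closure.

Write $\chi^\Psi=\chi\circ\Psi$. This operation is additive and invertible, so it preserves irreducibility. The image $\eta=1^\Psi$ of the trivial character is a homomorphism $\Gamma\to K^\times$. Replacing $\Psi$ by $x\mapsto\eta(x)^{-1}\Psi(x)$, we assume from now on that
$$1^\Psi=1 .$$
Then $\Psi^{-1}$ satisfies the same hypotheses. We will show that the matrices of $\Psi$ and $\Psi^{-1}$ have non-negative rational entries.

### 4.1. Fields of definition

Let $\chi$ be an irreducible $L$-character of degree $N$. The $L$-span of the image of a representation affording $\chi$ is a central simple $L$-algebra $D_\chi$ of degree $N$, whose reduced trace restricts to $\chi$. The character is afforded by a representation over $L'\supset L$ exactly when $L'$ splits $D_\chi$.

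The next proof uses idempotent lifting, in the manner familiar from the deformation theory of pseudocharacters.

**Lemma 4.1.** *If an irreducible character $\chi$ is afforded by a representation over $L$, then so is $\chi^\Psi$.*

*Proof.* Let $\rho:\Gamma\to\mathrm{GL}_N(L)$ afford $\chi$. We may assume $N\ge2$. We first construct an irreducible representation
$$\sigma:\Gamma\to\mathrm{GL}_{N+1}(L[[z]])\quad\text{with}\quad\operatorname{tr}\sigma=\chi+1 \pmod z .$$

If $\Gamma$ is free, start with $\rho\oplus1$ and add $z$ times generic matrices to the images of two free generators.

If $\Gamma$ is a closed surface group, then $H^1(\Gamma;\rho)\ne0$ because the Euler characteristic is negative. So there is a non-split extension $\sigma_0$ of $1$ by $\rho$, and it has only scalar endomorphisms. Such a representation is a smooth point of $\operatorname{Hom}(\Gamma,\mathrm{GL}_{N+1})$ [Go1]. This variety is absolutely irreducible [RBC], and the reducible representations form a proper closed subset. The completed local ring at $\sigma_0$ is a power series ring over $L$. Take for $\sigma$ a formal line through $\sigma_0$ not contained in the reducible locus.

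Now $\psi=(\operatorname{tr}\sigma)^\Psi$ is irreducible, has values in $L[[z]]$, and reduces to $\chi^\Psi+1$. The kernel of $L\Gamma\to D_{\chi^\Psi}$ and the augmentation ideal are distinct maximal ideals. So some $a\in L\Gamma$ maps to $0$ in $D_{\chi^\Psi}$ and has augmentation $1$.

By Newton's identities, the reduced characteristic polynomial of $a$ in $D_\psi$ has coefficients in $L[[z]]$ and reduces to $X^N(X-1)$. By Hensel's lemma it has a simple root in $L[[z]]$. The corresponding spectral projection is an idempotent of rank one in $D_\psi$. So $D_\psi$ is split over $L((z))$.

Thus $\psi$ is afforded by a representation over $L((z))$. The $L[[z]]$-span of its image is finitely generated, because the trace form is non-degenerate and takes values in $L[[z]]$ on that span. Hence the representation preserves a lattice. Reducing modulo $z$ gives a representation over $L$ with character $\chi^\Psi+1$. Semisimplify it and remove the trivial summand. ∎

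### 4.2. Integral units

Let $Q$ be a group that is poly-$\mathbb Z$ and virtually abelian. The elements with finitely many conjugates form a free abelian subgroup $\Delta$ of finite index. The algebra $KQ$ is a domain. It is finite over its center $O_Q=K[\Delta]^Q$, which is a normal domain. So
$$D_Q=KQ\otimes_{O_Q}\operatorname{Frac}O_Q$$
is a division algebra, finite-dimensional over its center $\operatorname{Frac}O_Q$. The following lemma adapts Higman's leading-term argument for units [Hi].

**Lemma 4.2.** *Let $\Lambda\subset D_Q^\times$ be a subgroup whose elements are all integral over $O_Q$. Then $\Lambda$ is solvable, and each element of $\Lambda$ has a positive power conjugate in $D_Q^\times$ to an element of $K^\times Q$.*

*Proof.* We use induction on the Hirsch length, the case $Q=1$ being trivial. Write $Q=Q_0\rtimes\mathbb Z$ with $Q_0$ poly-$\mathbb Z$. This gives a $\mathbb Z$-grading of $KQ$, and $O_Q$ is a graded subring.

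For $0\neq a\in KQ$, let $\deg a$ and $\operatorname{ord}a$ be the highest and lowest degrees in $a$, and let $\bar a$ be the part of highest degree. These extend to homomorphisms
$$\deg,\operatorname{ord}:D_Q^\times\to\mathbb Z,\qquad D_Q^\times\to D_Q^\times,\ \lambda\mapsto\bar\lambda .$$
Both $-\deg$ and $\operatorname{ord}$ are valuations. If $\deg\lambda=0$, then $\bar\lambda\in D_{Q_0}$.

Let $\lambda\in\Lambda$ have minimal polynomial $m(X)=X^n+a_1X^{n-1}+\dots+a_n$ over the center. By normality, $a_j\in O_Q$. Since $\lambda^{-1}$ is also integral, $a_n$ is a unit of $O_Q$, and so it is homogeneous.

By Wedderburn's factorization theorem [La, (16.9)], $m(X)=(X-\lambda_1)\cdots(X-\lambda_n)$ with each $\lambda_i$ conjugate to $\lambda$. Hence
$$\deg a_j\le j\deg\lambda,\qquad\operatorname{ord}a_j\ge j\operatorname{ord}\lambda ,$$
with equalities for $j=n$. It follows that $\deg\lambda=\operatorname{ord}\lambda=:d$, and that each non-zero $a_j$ is homogeneous of degree $jd$.

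Taking parts of highest degree in $m(\lambda)=0$ now gives $m(\bar\lambda)=0$. By the Skolem–Noether theorem, $\bar\lambda$ is conjugate to $\lambda$. In particular, $\lambda\mapsto\bar\lambda$ is injective on $\Lambda$. It embeds $\Lambda\cap\ker(\deg)$ in $D_{Q_0}^\times$, as a group of elements integral over $O_Q\cap KQ_0\subset O_{Q_0}$. By induction, $\Lambda$ is solvable, and the second assertion holds for elements of degree $0$.

Finally, $Q$ has a central element $\zeta$ of positive degree: multiply together the conjugates of an element of $\Delta$ of positive degree. For general $\lambda$, apply the degree-zero case to $\lambda^{\deg\zeta}\zeta^{-\deg\lambda}$ in the group $\Lambda\langle\zeta\rangle$. ∎

### 4.3. Induced characters

If $\Gamma$ is finitely generated, put $\Gamma_0=\Gamma$. Otherwise let $\Gamma_0$ be any finitely generated non-abelian free factor. We regard characters of $\Gamma_0$ as characters of $\Gamma$ by means of a retraction $\Gamma\to\Gamma_0$.

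Let $H$ be a normal subgroup of $\Gamma_0$ such that $G=\Gamma_0/H$ is finite and solvable, and let $H\subset P\subset\Gamma_0$ be a subgroup. Write $M_P=P^{\rm ab}\otimes\mathbb Q$ multiplicatively, and let $\theta_P:P\to M_P$ be the natural map. Define
$$\chi_P=\operatorname{Ind}_P^{\Gamma_0}\theta_P .$$
This character has values in the domain $K[M_P]$. Explicitly, for $x\in\Gamma_0$, the value $\chi_P(x)$ is the sum of $\theta_P(gxg^{-1})$ over the cosets $Pg$ with $gxg^{-1}\in P$.

The $G$-module $M_H$ contains the regular representation $\mathbb Q[G]$. This is the Chevalley–Weil–Gaschütz formula, obtained by taking the Euler characteristic of the cellular chain complex of the cover. The map $M_H\to M_P$ is the projection to the coinvariants of $P/H$. So the characters $x\mapsto\theta_P(gxg^{-1})$ of $H$ are distinct for distinct cosets $Pg$. Hence $\chi_P$ is irreducible.

**Lemma 4.3.** *There are a finite-index subgroup $S\subset\Gamma$ and a homomorphism $\mu:S\to M_P$ such that $\chi_P^\Psi=\operatorname{Ind}_S^\Gamma\mu$.*

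*Proof. Step 1: the algebra of $\chi_H^\Psi$.* Put $A=H^{\rm ab}$ and $Q=\Gamma_0/[H,H]$. Thus $Q$ is an extension of $G$ by $A$, given by a $2$-cocycle $c$.

The group $Q$ is poly-$\mathbb Z$. To see this, choose a subnormal series $\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_r=H$ with abelian quotients. Each $\Gamma_i^{\rm ab}$ is free abelian of finite rank, and $[\Gamma_i,\Gamma_i]/[\Gamma_{i+1},\Gamma_{i+1}]$ embeds in $\Gamma_{i+1}^{\rm ab}$.

The group $G$ acts faithfully on $A$. So $O_Q=K[A]^G$, and $E=\operatorname{Frac}K[A]$ is Galois over $F=\operatorname{Frac}O_Q$ with group $G$. The division algebra $D_Q$ is the crossed product $(E/F,G,c)$, and its reduced trace on $Q$ is $\chi_H$. Thus, over $F$, we have $D_{\chi_H}=D_Q$.

Let $D'=D_{\chi_H^\Psi}$, also taken over $F$. By Lemma 4.1 applied to $\Psi$ and $\Psi^{-1}$, the algebras $D'$ and $D_Q$ have the same splitting fields. By Amitsur's theorem [Am], their classes generate the same subgroup of the Brauer group of $F$. The order of a Brauer class has the same prime divisors as its index. So $[D']=j[D_Q]$ with $j>0$ prime to $|G|$. The two algebras have the same degree, hence
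$$D'\cong(E/F,G,c^j).$$

Let $Q_j$ be the extension of $G$ by $A$ with cocycle $c^j$. Choose $j'>0$ with $jj'=1$ modulo $|G|$. The $j'$-th power map on $A$ embeds $Q_j$ in $Q_{jj'}$, and $Q_{jj'}\cong Q$ because $|G|$ annihilates $H^2(G;A)$. So $Q_j$ is poly-$\mathbb Z$, and $D'\cong D_{Q_j}$.

*Step 2: solvability and eigenvalues.* By Step 1, $\chi_H^\Psi$ is the reduced trace of a homomorphism $\phi:\Gamma\to D_{Q_j}^\times$. Its values are $K$-linear combinations of values of $\chi_H$, so they lie in $K[A]^G=O_{Q_j}$. By Newton's identities, each $\phi(\gamma)$ is integral over $O_{Q_j}$.

By Lemma 4.2, $\phi(\Gamma)$ is solvable, and each $\phi(\gamma)$ has a positive power conjugate into $K^\times A$. So the roots of the reduced characteristic polynomial of $\phi(\gamma)$ lie in $K^\times M_H$.

Apply the ring homomorphism $K[M_H]\to K[M_P]$. It takes $\chi_H$ to
$$\operatorname{Ind}_H^{\Gamma_0}(\theta_P|_H)=\chi_P+\chi',$$
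where $\chi'$ is a character or zero. So it takes $\chi_H^\Psi$ to $\chi_P^\Psi+\chi'^\Psi$.

A semisimple representation affording this sum is trivial on $\ker\phi$, since its character is constant on the cosets of $\ker\phi$. Its characteristic polynomials are the images of those above, by Newton's identities. Therefore the irreducible representation $\sigma$ affording $\chi_P^\Psi$ has solvable image, and all its eigenvalues lie in $K^\times M_P$.

*Step 3: the form of $\sigma$.* By the Lie–Kolchin theorem, an irreducible solvable linear group is virtually abelian. By Clifford's theorem, $\sigma=\operatorname{Ind}_S^\Gamma\omega$, where $S$ has finite index and $\omega$ is irreducible and scalar on a finite-index subgroup.

For $\gamma\in S$, the eigenvalues of $\omega(\gamma)$ differ by roots of unity. So they all lie in $K^\times\mu(\gamma)$ for a single $\mu(\gamma)\in M_P$. Taking determinants shows that $\mu$ is a homomorphism. The irreducible representation $\omega_0=\mu^{-1}\omega$ has a $K$-valued character, so it is defined over $K$.

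Now apply the augmentation $K[M_P]\to K$. It takes $\chi_P$ to a permutation character $\pi$. So it takes $\chi_P^\Psi$ to
$$\pi^\Psi=\operatorname{Ind}_S^\Gamma\operatorname{tr}\omega_0 .$$
Since $\pi$ contains the trivial character and $1^\Psi=1$, the semisimple representation $\operatorname{Ind}_S^\Gamma\omega_0$ contains the trivial representation. By Frobenius reciprocity, $\omega_0$ is trivial. ∎

### 4.4. End of the proof

Finitely generated free groups and closed orientable surface groups are conjugacy $p$-separable; see [Pa]. Thus finitely many pairwise non-conjugate elements remain pairwise non-conjugate in some finite $2$-group quotient.

We also use the following observation. Let $y\in\Gamma_0$ and $P=\langle y\rangle H$. Then $P^{\rm ab}$ is torsion-free and $P/H$ is abelian. Hence, for $z\in\Gamma_0$ and $k\in\mathbb Z$:

$(*)$ *If the monomial $\theta_P(y^k)$ occurs in $\chi_P(z)$, then $z$ and $y^k$ are conjugate in $G$.*

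Write $\Psi(x)=\sum c_iy_i$ with distinct classes $y_i$. Choose $\Gamma_0$ containing representatives of all the $y_i$, and choose $H$ so that these are pairwise non-conjugate in $G$. Put $P=\langle y_1\rangle H$.

By $(*)$, the coefficient of $\theta_P(y_1)$ in $\chi_P(\Psi x)$ is $c_1$ times a positive integer. By Lemma 4.3, this coefficient is a non-negative integer. So $c_1\in\mathbb Q_{\ge0}$, and likewise every $c_i\in\mathbb Q_{\geq0}$.

The same applies to $\Psi^{-1}$. So there is no cancellation in $x=\sum c_i\Psi^{-1}(y_i)$, and each $\Psi^{-1}(y_i)$ with $c_i\ne0$ is a multiple of $x$. Hence $\Psi(x)$ has a single term. Its coefficient is $1$ because $1^\Psi=1$. Thus $\Psi$ is a permutation $\tau$ of $\hat\Gamma$.

Finally, let $y=\tau(x)$ and $z=\tau(x^k)$. Choose $\Gamma_0$ containing representatives of both, take any $H$ as above, and put $P=\langle y\rangle H$. The monomial $\theta_P(y)$ occurs in $\chi_P(y)=(\operatorname{Ind}_S^\Gamma\mu)(x)$. So it equals $\mu(x')$ for some conjugate $x'\in S$ of $x$. Then $\theta_P(y^k)=\mu(x'^k)$ occurs in $(\operatorname{Ind}_S^\Gamma\mu)(x^k)=\chi_P(z)$. By $(*)$ and conjugacy separability, $z=y^k$ as classes. This proves Theorem D. ∎

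## 5. Proof of Theorem A and Corollary B

### Step 1. A bijection of essential curves

Let $\alpha$ be an essential curve on $\Sigma$. By Proposition 3.1 and Theorem D, $\Psi=\Phi T_\alpha\Phi^{-1}$ has the form $x\mapsto\eta(x)\tau(x)$, where $\tau$ commutes with powers.

By Corollary 2.4(a), $\Phi(Z_\alpha)$ is the set of elements whose $\Psi$-orbit spans a finite-dimensional space. So it is spanned by the set $Y$ of $\tau$-periodic classes. This set is closed under powers.

The element $u=\Phi(\alpha)$ is non-central, has support in $Y$, and commutes with every class in $Y$. By Lemma 2.1, no class in the support of $u$ crosses a class in $Y$. Choose a non-central class in that support. It does not cross itself, so it is a power of an essential curve $\alpha'$, and $\Phi(Z_\alpha)\subset Z_{\alpha'}$.

The same argument for $\Phi^{-1}$ gives $\Phi^{-1}(Z_{\alpha'})\subset Z_\beta$ for some essential curve $\beta$. By Lemma 2.2(b), $\beta=\alpha^{\pm1}$. Hence, writing $C'$ for the center of $\mathfrak g(\Sigma')$,
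$$\Phi(Z_\alpha)=Z_{\alpha'},\qquad\Phi(A_\alpha\oplus C)=A_{\alpha'}\oplus C'.\tag{4}$$
In particular, $\alpha\mapsto\alpha'$ is a bijection between the sets of unoriented essential curves.

### Step 2. Intersection numbers and powers

Orient $\alpha$ and $\alpha'$, and let $R$ act on the two Lie algebras through them. By (4), there is an automorphism $\Phi_R$ of $R$, linear in the $p_k$, such that $\Phi(ru)=\Phi_R(r)\Phi(u)$. Corollary 2.4(b) gives
$$i(\alpha',\Phi u)=i(\alpha,u).\tag{5}$$

There is a class $x\in\mathfrak g_{1,1}$: multiply two loops, one on each side of $\alpha$, that are not powers of $\alpha$. The ideal $\Phi_R(\mathfrak p_{1,1})=\operatorname{Ann}_R(\Phi x)$ is prime. By Corollary 2.4(b), it equals $\mathfrak p_{a,b}$ for some $a+b=2$.

The automorphism $\Phi_R$ preserves $\mathfrak p_{0,0}=(p_k)_k$, and setting $t_1=t_2$ shows that $\mathfrak p_{1,1}\subset\mathfrak p_{0,0}$. On the other hand, $\mathfrak p_{2,0}$ and $\mathfrak p_{0,2}$ are not contained in $\mathfrak p_{0,0}$, since they contain, respectively,
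$$(p_1^2\mp p_2)(p_{-1}^2\mp p_{-2})-4.$$
So $\Phi_R(\mathfrak p_{1,1})=\mathfrak p_{1,1}$.

In $M_{1,1}$ we have $p_k=t_1^k-t_2^k$, so the fraction field of $R/\mathfrak p_{1,1}$ is $K(t_1,t_2)$. Thus $\Phi_R$ induces an automorphism $(t_1,t_2)\mapsto(f_1,f_2)$ of this field. Write $\Phi_R(p_k)=\sum_{j\neq0}m_{kj}p_j$ and $P_k(t)=\sum_{j\ne0}m_{kj}t^j$. Then
$$f_1^k-f_2^k=P_k(t_1)-P_k(t_2)\qquad(k\ne0).\tag{6}$$

Apply $\partial_1\partial_2$ to (6), where $\partial_i=\partial/\partial t_i$. The right side vanishes. The four sequences $kf_i^k$ and $k^2f_i^k$ are linearly independent over $K(t_1,t_2)$. The coefficients of $k^2f_i^k$ therefore give
$$\partial_1f_i\cdot\partial_2f_i=0\qquad(i=1,2).$$
So one of $f_1,f_2$ is a rational function $f(t_1)$ of degree one, and the other is a function of $t_2$.

By (6), $P_k\mp f^k$ is constant, with a sign independent of $k$. Taking $k=\pm1$ shows that $f$ is a unit of $K[t^{\pm1}]$. Hence $f=ct^e$ with $e=\pm1$, and $\Phi_R(p_k)=\pm c^kp_{ek}$. In other words,
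$$\Phi(\alpha^k)\equiv d_\alpha\,c^k\,\alpha'^{\,ek},\qquad d_\alpha\in\{\pm1\}.\tag{7}$$
Together, (5) and (7) show that $i(\alpha',\beta')=i(\alpha,\beta)$ for all essential curves $\alpha,\beta$.

### Step 3. The homeomorphism

The bijection $\alpha\mapsto\alpha'$ is in particular an isomorphism of curve complexes. If either surface has infinite type, every such isomorphism is induced by a homeomorphism [BDR, Theorem 1.3], [HMV1].

Suppose both surfaces have finite type. On a surface of type $(g,n)$, the largest number of disjoint essential curves is $3g-3+n$. The genus is the largest number of mutually disjoint pairs of curves meeting once. So $\Sigma$ and $\Sigma'$ are homeomorphic. There are three cases.

- If $3g-3+n=0$, there are no essential curves and nothing more to prove.
- If $3g-3+n=1$, joining curves of minimal positive intersection gives the Farey graph. Its automorphism group $\mathrm{PGL}_2(\mathbb Z)$ is realized by homeomorphisms.
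- If $3g-3+n\ge2$, every automorphism of the curve complex that preserves separating curves is induced by a homeomorphism [Iv, Ko, Lu]. Our bijection preserves separating curves, since these are the curves that meet no curve exactly once.

In all cases there is a homeomorphism $h$ with $h(\alpha)=\alpha'$ for all unoriented $\alpha$. Part (2) of Theorem A is now (5).

### Step 4. The sign

It remains to show that $d_\alpha=\deg h$. Replacing $\Phi$ by $\deg(h)h_*^{-1}\Phi$, we may assume that $h$ is the identity. Fix $\alpha$ and write $T=T_\alpha$. Composing with reversal if necessary, we may assume $e=1$ in (7). Suppose $d_\alpha=-1$, so that $\Phi_R(p_k)=-c^kp_k$.

If $\alpha$ is non-separating, choose a simple curve $\beta\in\mathfrak g_{1,0}$. Then $p_2\beta=p_1^2\beta$ and $T\beta=p_1\beta$. The first relation gives $-p_2\Phi(\beta)=p_1^2\Phi(\beta)$. So, modulo the center, $\Phi(\beta)$ is a multiple of $\beta^{-1}\in\mathfrak g_{0,1}$. The second relation then shows that $\Phi(T\beta)$ is a multiple of $p_1\beta^{-1}=-T^{-1}\beta^{-1}$.

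If $\alpha$ is separating, choose a simple curve $\beta\in\mathfrak g_{1,1}$. On $\mathfrak g_{1,1}$ the operators $p_2\pm p_1^2$ are injective, and
$$(p_2-p_1^2)\,T=p_2+p_1^2 .$$
Applying $\Phi$ gives $(p_2+p_1^2)\Phi(T\beta)=(p_2-p_1^2)\Phi(\beta)$. By (7), both $\Phi(\beta)$ and $\Phi(T\beta)$ lie in $\mathfrak g_{1,1}\oplus C$. So $\Phi(T\beta)\equiv T^{-1}\Phi(\beta)$.

In both cases, (7) shows that $T\beta$ and $T^{-1}\beta$ are the same unoriented curve. This contradicts Corollary 2.4(a). So $d_\alpha=1$, and Theorem A is proved. ∎

### Proof of Corollary B

(1) A homeomorphism $h$ gives the isomorphism $\deg(h)h_*$, and an isomorphism over $\mathbb Z$ gives one over $\mathbb Q$. By Theorem A, it remains to distinguish the non-hyperbolic surfaces.

The algebras of the sphere and the plane are one-dimensional. That of the annulus is abelian and infinite-dimensional. All others are non-abelian.

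For the torus, the algebra is $K[x^{\pm1},y^{\pm1}]$ with bracket $xy$ times the Jacobian. Its center is one-dimensional. The centralizer of a non-central element consists of the elements algebraically dependent on it, so it is abelian.

No hyperbolic surface has both properties. The thrice-punctured sphere has infinite-dimensional center. Any other hyperbolic surface has an essential curve $\alpha$. Its centralizer $Z_\alpha$ contains a self-crossing class together with all its powers, so it is non-abelian by Lemma 2.1.

(2) For these surfaces the extended mapping class group acts faithfully on unoriented essential curves [Lu, HMV2]. So $\Phi\mapsto h$ is a well-defined homomorphism, and $h\mapsto\deg(h)h_*$ is a section. ∎

## 6. Proof of Theorem C

Let $\mathfrak g^\circ$ be the span of the non-trivial classes. By (1), the trivial class occurs in no bracket. So $\mathfrak g=K1\oplus\mathfrak g^\circ$ as Lie algebras.

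Turaev's cobracket $\delta:\mathfrak g^\circ\to\mathfrak g^\circ\otimes\mathfrak g^\circ$ is defined by
$$\delta(y)=\sum_p\big(y_p'\otimes y_p''-y_p''\otimes y_p'\big).$$
Here $p$ runs over the double points of a generic representative, $y_p'$ and $y_p''$ are the two lobes at $p$ ordered by the orientation, and trivial lobes are set to zero. It makes $\mathfrak g^\circ$ a Lie bialgebra [Tu]. Thus $\delta$ satisfies the co-Jacobi identity and
$$\delta[u,w]=u\cdot\delta w-w\cdot\delta u.\tag{8}$$
It vanishes on powers of simple closed curves.

Choose a pair of pants in $\Sigma$ with two non-isotopic boundary curves $a$ and $b$, where $a$ is essential and $b$ is separating and non-trivial. If $\Sigma$ has positive genus, cut a one-holed torus with boundary $b$ along a non-separating curve $a$. If $\Sigma$ is planar, take any pair of pants adjacent to an essential curve $a$.

Let $x$ be the figure eight in this pair of pants with lobes $a$ and $b$. Orient $a$ and $b$ as the lobes of $x$.

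Define $\psi:\mathfrak g^\circ\to K$ by $\psi(y)=1$ if the class $y$ is homologous to $b$, and $\psi(y)=0$ otherwise. Then $\psi$ vanishes on brackets. Indeed, $\psi([y,z])$ is zero unless $y+z=b$ in homology. In that case it is the algebraic intersection number $y\cdot z=y\cdot b$, which is zero because $b$ separates.

Put
$$\partial=(\psi\otimes\mathrm{id})\circ\delta,\qquad\partial(1)=0.$$
By (8) and the vanishing of $\psi$ on brackets, $\partial$ is a derivation of the bracket. By the co-Jacobi identity, it is a coderivation of $\delta$. (Both are general facts about Lie bialgebras.) It is locally nilpotent, because a lobe of a loop has fewer double points than the loop.

So $\Phi_s=\exp(s\partial)$ is a one-parameter group of automorphisms of $\mathfrak g$. These automorphisms preserve $\delta$ and fix all powers of simple closed curves.

Finally, $\delta(x)=\pm(a\otimes b-b\otimes a)$. Hence
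$$v=\partial x=\pm\big(\psi(a)\,b-a\big)$$
is non-central by Lemma 2.2(a), and $\partial v=0$. Therefore $\Phi_s(x)=x+sv$. ∎

## References

[Am] S. A. Amitsur, Generic splitting fields of central simple algebras, *Ann. of Math.* 62 (1955).

[BDR] J. Bavard, S. Dowdall, K. Rafi, Isomorphisms between big mapping class groups, *Int. Math. Res. Not.* (2020); arXiv:1708.08383.

[Ch] M. Chas, Minimal intersection of curves on surfaces, *Geom. Dedicata* 144 (2010).

[CG] M. Chas, S. Gadgil, The extended Goldman bracket determines intersection numbers for surfaces and orbifolds, *Algebr. Geom. Topol.* 16 (2016); arXiv:1209.0634.

[CK] M. Chas, A. Kabiraj, Turaev cobracket, synthetic geometry and applications, arXiv:2610.17235.

[DGN] S. Das, S. Gadgil, A. K. Nair, The Goldman bracket characterizes homeomorphisms between noncompact surfaces, *Algebr. Geom. Topol.* 25 (2025), 3585–3601.

[Et] P. Etingof, Casimirs of the Goldman Lie algebra of a closed surface, *Int. Math. Res. Not.* (2006).

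[Ga] S. Gadgil, The Goldman bracket characterizes homeomorphisms, *C. R. Math. Acad. Sci. Paris* 349 (2011).

[Go1] W. M. Goldman, The symplectic nature of fundamental groups of surfaces, *Adv. Math.* 54 (1984).

[Go2] W. M. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, *Invent. Math.* 85 (1986).

[HMV1] J. Hernández Hernández, I. Morales, F. Valdez, Isomorphisms between curve graphs of infinite-type surfaces are geometric, *Rocky Mountain J. Math.* 48 (2018).

[HMV2] J. Hernández Hernández, I. Morales, F. Valdez, The Alexander method for infinite-type surfaces, *Michigan Math. J.* 68 (2019).

[Hi] G. Higman, The units of group-rings, *Proc. London Math. Soc.* 46 (1940).

[Iv] N. V. Ivanov, Automorphisms of complexes of curves and of Teichmüller spaces, *Int. Math. Res. Not.* (1997).

[Ka] A. Kabiraj, Center of the Goldman Lie algebra, *Algebr. Geom. Topol.* 16 (2016).

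[KK] N. Kawazumi, Y. Kuno, The logarithms of Dehn twists, *Quantum Topol.* 5 (2014).

[Ki] S. Y. Kim, Algebraic mapping class group rigidity, arXiv:2508.09421.

[Ko] M. Korkmaz, Automorphisms of complexes of curves on punctured spheres and on punctured tori, *Topology Appl.* 95 (1999).

[La] T. Y. Lam, *A First Course in Noncommutative Rings*, 2nd ed., Springer, 2001.

[Lu] F. Luo, Automorphisms of the complex of curves, *Topology* 39 (2000).

[MS] J. Marché, C.-L. Simon, Automorphisms of character varieties, *Ann. H. Lebesgue* 4 (2021).

[Pa] L. Paris, Residual $p$ properties of mapping class groups and surface groups, *Trans. Amer. Math. Soc.* 361 (2009).

[RBC] A. S. Rapinchuk, V. V. Benyash-Krivetz, V. I. Chernousov, Representation varieties of the fundamental groups of compact orientable surfaces, *Israel J. Math.* 93 (1996).

[Ta] R. Taylor, Galois representations associated to Siegel modular forms of low weight, *Duke Math. J.* 63 (1991).

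[Tu] V. G. Turaev, Skein quantization of Poisson algebras of loops on surfaces, *Ann. Sci. École Norm. Sup.* 24 (1991).
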